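\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{geometry}
\usepackage[square,comma]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\im}{\operatorname{imb}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\Iscr}{\mathcal{I}}
\newcommand{\Ascr}{\mathcal{A}}

\begin{document}

\title{Orienteering in planar digraphs \\ has a quasi-polynomial approximation scheme}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a deterministic $(1-\epsilon)$-approximation algorithm for orienteering in planar digraphs
that runs in quasi-polynomial time for every fixed $\epsilon>0$.
Costs and prizes are arbitrary nonnegative numbers, and the budget is never exceeded.
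The same holds for digraphs of bounded genus.

One part of the proof works in every digraph: it reduces orienteering to a problem in which both the cost
and the prize may be missed by a small factor.
With this reduction we also obtain a randomized quasi-polynomial approximation scheme
for undirected graphs that exclude a fixed minor.
\end{abstract}

\section{Introduction}

An instance of \emph{orienteering} consists of a digraph $G=(V,E)$ with $n\ge2$ vertices,
costs $c:E\to\mathbb{Q}_{\ge0}$, prizes $p:V\to\mathbb{Q}_{\ge0}$, vertices $s$ and $t$ (possibly equal), and a budget $B$.
The task is to find an $s$-$t$-walk of cost at most $B$ whose vertex set has maximum total prize.
We regard an undirected edge as two opposite arcs of equal cost.

For undirected graphs, \citet{Blum} gave the first constant-factor approximation for the rooted problem and proved APX-hardness,
and \citet{CKP} obtained the factor $2+\epsilon$.
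For digraphs, the algorithm of \citet{NR} has ratio $O(\log n)$, because the standard LP for the asymmetric traveling
salesman problem (ATSP) has constant integrality ratio \citep{STV}.
The quasi-polynomial algorithm of \citet{CP} also has a logarithmic ratio.

Approximation schemes were found by \citet{CH} for Euclidean spaces of fixed dimension and, with quasi-polynomial
running time, by \citet{RS} for doubling metrics.
For the traveling salesman problem, the other classical setting with an approximation scheme is that of
undirected planar graphs \citep{AGKKW}.
To our knowledge, no such scheme was known for orienteering, even in quasi-polynomial time.
In this paper we give one, and it works for planar \emph{digraphs}.
Digraphs of small genus model road networks with one-way streets; they were studied in the context of ATSP by
\citet{OS}, \citet{ES}, and \citet{MSS}.

\subsection{Flows with ports}

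A walk can enter a part of the graph many times, so we work with a more general problem.
For $x\in\mathbb{R}^E$ let $c(x):=\sum_e c(e)x_e$ and $\partial x(v):=x(\delta^+(v))-x(\delta^-(v))$,
where $\delta^+(v)$ and $\delta^-(v)$ contain the arcs leaving and entering $v$.
The set of arcs with exactly one end in $S\subseteq V$ is $\delta(S)$, and $d(v,w)$ is the distance from $v$ to $w$.
We identify a walk with its incidence vector. Connected components always refer to the underlying undirected graph.

An \emph{instance} $\Iscr$ consists of $G$, $c$, $p$, \emph{sources} $s_1,\dots,s_k$ and \emph{sinks} $t_1,\dots,t_k$
($k\ge1$, repetitions allowed), a partition $\Pi$ of the set $\{s_1,\dots,s_k,t_1,\dots,t_k\}$ of \emph{ports}, and a \emph{quota} $q$.
Let $b(v)$ be the number of sources at $v$ minus the number of sinks at $v$.

The \emph{skeleton} of a vector $x\ge0$ is the graph $(V,\{e: x_e\ge1\})$.
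We call $x$ \emph{linked} if every class of $\Pi$ lies within one component of the skeleton.
It \emph{collects} the vertices whose component contains a port, and $p(x)$ is their total prize.
For $\alpha\ge1$, an \emph{$\alpha$-solution} is a linked vector $x\ge0$ with $\partial x=\alpha b$.
A \emph{solution} is an integral $1$-solution, and $\opt$ is the minimum cost of a solution with $p(x)\ge q$.
For $k=1$ and $\Pi=\{\{s_1,t_1\}\}$, a solution contains an $s_1$-$t_1$-walk through all collected vertices.

For a potential $a\in\mathbb{R}^V$ let $c^a(v,w):=c(v,w)+a_v-a_w$. Then
\begin{equation}\label{eq:potential}
 c^a(x)\ =\ c(x)+\langle a,\partial x\rangle ,
\end{equation}
and for an $\alpha$-solution the last term equals $\alpha\sum_i(a_{s_i}-a_{t_i})$.

\subsection{Our results and techniques}

Our main result (Theorem~\ref{thm:main}) is a $(1-\epsilon)$-approximation algorithm for orienteering in digraphs
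embedded in a surface of Euler genus $g$. Its running time is $2^{((g+1)\log n/\epsilon)^{O(1)}}$.
Here and below we omit a factor that is polynomial in the input size.
We do not achieve polynomial running time.

Our approach has parallels with the work of \citet{KTV} on the path version of ATSP, which builds on \citet{FS}.
They close the instance with a feedback path from $t$ to $s$, solve the closed instance, and merge the resulting walks.
Their loss is governed by the difference $a_s-a_t$ of two dual potentials, which is the value of additional flow from $s$ to $t$,
and their key lemma bounds this value.

We work with all vertices of a separator at once.
We identify these vertices, let potentials put a price on the flow that jumps between them, and solve the separated parts recursively.
This yields many flows whose average is balanced.
In Section~\ref{sec:merge} we merge them with almost no loss; this step uses the embedding and differs from the merging in \citet{KTV}.

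The potential differences are again the obstacle. A bound like theirs would enlarge the error by a constant factor on each
of $\log n$ levels of recursion.
In Section~\ref{sec:recursion} we therefore send slightly more flow, and compare the cost of an $\alpha$-solution to $\alpha\cdot\opt$.
By \eqref{eq:potential}, the potentials cancel in this comparison.
The value of the additional flow then needs to be bounded only once, at the end.

The resulting algorithm may exceed the budget by a factor $1+\epsilon$.
Section~\ref{sec:budget} removes this violation.
Following \citet{CH}, who refine the notion of excess of \citet{Blum}, we gain some slack by skipping a piece of an optimum walk.
This slack can be tiny compared to $B$. We show that, in any digraph, all of the walk except for a part
of cost proportional to the slack can be found by dynamic programming.
Section~\ref{sec:minor} applies this to undirected minor-free graphs.

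\section{Preliminaries}

Throughout, $n$ is the number of vertices of the input graph, and logarithms are binary.
Up to the end of Section~\ref{sec:recursion}, prizes are integers with $p(V)\le n^3$.
We assume that an embedding is given; for fixed $g$ it can be computed in linear time \citep{Mohar}.
Deleting and contracting arcs does not increase the Euler genus, and embeddings of connected graphs are taken to be cellular.

Guarantees are claimed only if $\opt<\infty$.
To \emph{guess} an object means to try all possibilities, abort branches that exceed the time bound,
discard results that are infeasible or have too little prize, and keep the best remaining one.
We use the following property of the ellipsoid method \citep{GLS}:
if a polytope is given by a separation oracle whose inequalities have polynomial encoding length, and the polytope is empty,
then polynomially many oracle calls produce an inconsistent set of inequalities.

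\begin{proposition}\label{prop:short}
Let $u$ be the number of vertices of positive prize.
Some optimum solution is the sum of $k$ walks, using each source and each sink once, that are composed of at most
$3k+u$ shortest paths in total. It has at most $n(3k+n)$ arcs and can be found in time $n^{O(k+u)}$.
\end{proposition}

\begin{proof}
Take an optimum solution and delete the arcs in components without ports.
Add a vertex with an arc to each source and an arc from each sink. An Euler tour now gives $k$ walks, possibly without arcs.
For each edge of a maximal forest in their intersection graph, mark a common vertex on the two walks.
Also mark one visit to each collected vertex of positive prize.
Cut the walks at the marks and replace each piece by a shortest path.
\end{proof}

Let $f$ be a solution given as the sum of $k$ walks from the sources to the sinks.
A \emph{run} in $S\subseteq V$ is a maximal subwalk of one of them inside $S$.
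The \emph{induced instance} $\Iscr[S]$ has graph $G[S]$. Its sources and sinks are the first and last vertices of the runs.
Two ports are in the same class if $f$ connects them within $G[S]$, and the quota is the prize of the vertices on the runs.
The restriction $f[S]$ of $f$ to $G[S]$ is a solution of $\Iscr[S]$ that meets this quota. Sets without runs are ignored.

\begin{proposition}\label{prop:glue}
Let $V_1,\dots,V_l$ be a partition of $V$, let $f':=f-\sum_i f[V_i]$, and let $x_i$ be an $\alpha$-solution of $\Iscr[V_i]$.
Then $x:=\alpha f'+\sum_i x_i$ is an $\alpha$-solution of $\Iscr$ with $p(x)\ge\sum_i p(x_i)$.
\end{proposition}

\begin{proof}
We have $\partial x_i=\alpha\,\partial f[V_i]$, so $\partial x=\alpha b$.
If two ports of the induced instances are joined by a path in the skeleton of $f$, then they are also connected in the skeleton of $x$:
the arcs of $f'$ cut the path into pieces whose ends belong to a common class.
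Every port of $\Iscr$ is a port of an induced instance, and $f$ connects every port of an induced instance to a port of $\Iscr$.
Both claims follow.
\end{proof}

An arc is \emph{backward} for an ordered partition $(X_1,\dots,X_l)$ of $V$ if it goes from $X_i$ to $X_j$ with $j<i$.
The next statement is a directed low-diameter decomposition (cf.\ \citet{BNW}).
We include the region-growing proof, which goes back to \citet{Seymour} and \citet{ENSS}.

\begin{proposition}\label{prop:ldd}
There is a $\lambda=O(\log^2n)$ with the following property.
Given a digraph with positive integer costs and $\Delta>0$, we can compute in polynomial time a list of ordered partitions
in which every part induces a subgraph of diameter at most $\Delta$, such that for every $w\in\mathbb{R}^E_{\ge0}$
the backward arcs of one of them have total $w$-value at most $\lambda c(w)/\Delta$.
\end{proposition}

\begin{proof}
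First fix $w$ with $c(w)=1$. Start with the single part $V$.
Suppose a part $X$ contains vertices $v,v'$ such that the distance from $v$ to $v'$ in $G[X]$ exceeds $\Delta$.
The out-ball of $v$ and the in-ball of $v'$ of radius $\Delta/2$ in $G[X]$ are disjoint.
By symmetry, assume that the former has at most $|X|/2$ vertices.
Let $X^\rho$ be the out-ball of radius $\rho$ and let $\gamma(\rho):=\frac1n+\int_0^\rho w(\delta^+_{G[X]}(X^\tau))\,d\tau$.
Then $\gamma(\rho)-\frac1n$ is at most the sum of $c(e)w_e$ over the arcs of $G[X]$ with tail in $X^\rho$, and hence at most $1$.
So some $\rho\le\Delta/2$ satisfies $w(\delta^+_{G[X]}(X^\rho))\le\frac{2\ln(n+1)}{\Delta}\gamma(\rho)$.
Replace $X$ by $(X\setminus X^\rho,X^\rho)$.
There are fewer than $n$ such steps. Whenever an arc is counted in $\gamma(\rho)$, it is cut or its part is halved.
Thus the backward arcs have value at most $\lambda/(2\Delta)$, where $\lambda\ge4\ln(n+1)(\log n+2)$ is an integer.

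This procedure is a separation oracle for the empty polytope of all $w\ge0$ with $c(w)=1$ that give value at least
$\lambda/\Delta$ to the backward arcs of every admissible partition. The ellipsoid method yields the list.
\end{proof}

We call an embedded digraph \emph{$\Delta$-small} if all distances and arc costs are at most $\Delta$ and every face
has at most three sides. Loops and parallel arcs are allowed.
The following separators are those of \citet{LT} and \citet{Thorup}, combined with the tree-cotree decomposition of \citet{Eppstein}.
\citet{FM} bought and contracted such separators for directed Steiner trees.

\begin{proposition}\label{prop:separator}
Let $G$ be $\Delta$-small, $r\in V$, $w\in\mathbb{Q}^V_{\ge0}$, and $K\in\mathbb{N}$.
We can compute in polynomial time a closed walk $Q$ through $r$ of cost $O((g+K)\Delta)$ such that every face of the subgraph $Q$
is an open disc, and the vertices of $G$ inside this disc have total weight at most $w(V)/K$.
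\end{proposition}

\begin{proof}
Let $T$ be a shortest-path arborescence rooted at $r$, and let $T^*$ be a spanning tree of the dual graph that uses no arc of $T$.
By Euler's formula, the set $X$ of arcs in neither tree has at most $g$ elements.
Call $v$ heavy if $w(v)>w(V)/(3K)$, and move the weight of every other vertex to an incident face.
Each face gets at most $w(V)/K$.
Root $T^*$. As long as there is a node whose subtree weighs more than $w(V)/K$, delete the at most three edges at a lowest such node.
This deletes a set $X'$ of at most $3K$ edges, and each component of $T^*-X'$ weighs at most $w(V)/K$.

These components correspond to the faces of $T\cup X\cup X'$, which are open discs.
This remains true when we prune $T$ to the paths from $r$ to the heavy vertices and to the ends of the arcs in $X\cup X'$.
The pruned graph is covered by $O(g+K)$ closed walks through $r$ of cost at most $3\Delta$ each. Let $Q$ be their concatenation.
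As $Q$ is connected, its additional arcs only divide the discs into discs.
\end{proof}

\section{Merging two flows}\label{sec:merge}

In this section we fix an instance with a $\Delta$-small graph, a port $r$, a closed walk $Q_0$ through $r$, and $\alpha\in[1,2]$.
The \emph{imbalance} of $x$ is $\im(x):=\partial x-\alpha b$.
We call $x\ge0$ \emph{relaxed} if it is linked and $\im(x)$ vanishes outside $V(Q_0)$.

The average of two relaxed vectors may have a skeleton without any arcs.
We construct a substitute that follows one of the two vectors almost everywhere.
To this end we describe circulations by heights on the faces (see \citet{KNK}) and use a random shift, as in \citet{Baker}.

\begin{lemma}\label{lem:merge}
Let $K\ge8$ be an integer. Given relaxed vectors $x_1$ and $x_2$, we can compute in time polynomial in $K$ and the input size
a relaxed vector $x$ with
\begin{enumerate}[(i)]
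\item $\im(x)=\bigl(\frac12+\frac1K\bigr)\bigl(\im(x_1)+\im(x_2)\bigr)$,
\item $c(x)\le\bigl(\frac12+\frac1K\bigr)\bigl(c(x_1)+c(x_2)\bigr)+O\bigl(k\Delta/K+K^2c(Q_0)+K^2(g+K)\Delta\bigr)$, and
\item $p(x)\ge\bigl(\frac12-\frac4K\bigr)\bigl(p(x_1)+p(x_2)\bigr)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w(v)$ be $p(v)$ times the number of indices $i\in\{1,2\}$ for which $x_i$ collects $v$. So $w(V)=p(x_1)+p(x_2)$.
Apply Proposition~\ref{prop:separator} and append $Q_0$ to the resulting walk; call the result $Q$.
The faces of $Q$ are called \emph{regions}. They are open discs of weight at most $w(V)/K$.
From now on, a face is a face of $G$.

\medskip\noindent\emph{Heights.}
Choose an orientation of each region. The boundary of a face $\varphi$, traversed accordingly, is a signed circulation $C_\varphi$.
For a real function $h$ on the faces let $\nabla h:=\sum_\varphi h(\varphi)C_\varphi$.
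Then $\partial\nabla h=0$ and $|(\nabla h)_e|\le2\max|h|$ for all $e$.
For an arc $e$ not in $Q$, the value $(\nabla h)_e$ is $h$ to the left of $e$ minus $h$ to the right of $e$.

Let $f_0$ be the sum of shortest feedback paths from $t_l$ to $s_l$ for $l=1,\dots,k$, and let $y_i:=x_i+\alpha f_0$.
Then $c(y_i)\le c(x_i)+2k\Delta$ and $\partial y_i=\im(x_i)$.
Collapsing the boundary of a region to one vertex gives a connected graph on the sphere, whose faces are the faces of $G$ in that region.
In this graph $y_i$ is conserved at all other vertices, so it is a circulation.
Hence there are functions $h_1,h_2$ on the faces with $\nabla h_i=y_i$ on all arcs not in $Q$.

\medskip\noindent\emph{Cells.}
Writing $\{\cdot\}$ for the fractional part, define
\[ \Theta\ :=\ \tfrac1K(y_1+y_2)-\nabla\bigl(\{h_1/K\}+\{h_2/K\}\bigr). \]
On the arcs of $Q$ it differs from $\frac1K(y_1+y_2)$ by at most $4$.
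On the other arcs it equals $\nabla\lfloor h_1/K\rfloor+\nabla\lfloor h_2/K\rfloor$, and both summands are nonnegative integers.
If we add to $h_1$ and $h_2$ a constant chosen uniformly from $[0,K)$, the expectation of $\Theta$ on these arcs is $\frac1K(y_1+y_2)$.
So we can fix the constant such that
\begin{equation}\label{eq:theta}
 c(\Theta)\ \le\ \tfrac1K\bigl(c(x_1)+c(x_2)+4k\Delta\bigr)+4c(Q).
\end{equation}
The \emph{color} of a face $\varphi$ is the pair $(\lfloor h_1(\varphi)/K\rfloor,\lfloor h_2(\varphi)/K\rfloor)$.
Let $Z$ be the vertex set of the component containing $r$ in the graph formed by $Q$ and the arcs with $\Theta_e>0$.
The components of $G-Z$ are called \emph{cells}.

We claim that for each cell $C$ all faces incident to arcs of $\delta(C)$ have the same color.
The cell lies in one region. In the spherical graph of this region, both $C$ and its complement are connected:
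every vertex of $Z$ is joined to the collapsed boundary within $Z$, and every other cell has a neighbor in $Z$.
So $\delta(C)$ is a minimal cut, and its dual is a cycle.
Each $e\in\delta(C)$ is outside $Q$ and has $\Theta_e=0$, so its two sides have the same color. This proves the claim.
In particular, the values of $h_2-h_1$ on these faces lie in an interval $J_C$ of length $2K$.

For $\sigma\in[0,K^2)$ let $\psi(z)$ be the distance of $z\in\mathbb{R}$ from $\sigma+2K^2\mathbb{Z}$.
This function has values in $[0,K^2]$ and slopes $\pm1$, and its breakpoints are $K^2$ apart.
A cell $C$ is \emph{good} if $\psi$ is affine on $J_C$, and \emph{bad} otherwise.
For uniformly random $\sigma$, each cell is bad with probability at most $2/K$.
By Markov's inequality we can fix $\sigma$ such that the bad cells have total weight at most $6w(V)/K$ and contain at most $12k/K$ ports.
For $\sigma$, as for the constant above, only polynomially many values need to be tried.

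\medskip\noindent\emph{Mixing.}
Let $\tau$ assign a sign $\pm1$ to each region, and thus to each face. Consider
\[ \tilde x^\tau\ :=\ \tfrac12(x_1+x_2)+\tfrac12\nabla\bigl(\tau\cdot\psi(h_2-h_1)\bigr). \]
On the arcs of $Q$ we have $\tilde x^\tau\ge-K^2$.
On every other arc $\nabla(h_2-h_1)=x_2-x_1$, and since $\psi$ is $1$-Lipschitz, $\tilde x^\tau$ lies between $x_1$ and $x_2$.
If $C$ is good, then $\tilde x^\tau=x_i$ on all of $\delta(C)$, where $i=2$ if the slope of $\psi$ on $J_C$ equals the sign of the region of $C$,
and $i=1$ otherwise. We call $i$ the \emph{type} of $C$.

Let $x^\tau$ arise from $\tilde x^\tau$ by using $x_i$ also on the arcs inside $C$, for every good cell $C$ and its type $i$.
Both $\partial\tilde x^\tau$ and $\partial x_i$ equal $\alpha b$ on $C$, so
$\partial x^\tau=\partial\tilde x^\tau=\frac12(\partial x_1+\partial x_2)$.
Changing $\tau$ to $-\tau$ swaps all types. Therefore
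\begin{equation}\label{eq:complement}
 x^\tau+x^{-\tau}\ =\ x_1+x_2 .
\end{equation}

Let $A(\tau)$ be the sum, over all good cells $C$, of the prize that $x_i$ collects in $C$, where $i$ is the type of $C$.
Then $A(\tau)+A(-\tau)$ equals the total weight $w_{\rm good}$ of the good cells.
Changing the sign of one region changes $A$ by at most $w(V)/K$.
So by changing the signs from $+1$ to $-1$ one at a time, we find a $\tau$ with $|A(\tau)-\frac12w_{\rm good}|\le w(V)/K$.
The same inequality holds for $-\tau$. By \eqref{eq:complement} we may thus assume $c(x^\tau)\le\frac12(c(x_1)+c(x_2))$.

\medskip\noindent\emph{The merged vector.}
For each port in a bad cell take a closed walk of cost at most $2\Delta$ through this port and $r$, and let $f_1$ be the sum of these walks. We set
\[ x\ :=\ x^\tau+\Theta+(K^2+5)\,Q+f_1 . \]
Then $x\ge0$, and its skeleton contains $Q$ and all arcs with $\Theta_e>0$. So it connects $Z$ to $r$.
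Property (i) follows from $\partial\Theta=\frac1K(\im(x_1)+\im(x_2))$, and (ii) follows from \eqref{eq:theta} and the choice of $\sigma$ and $\tau$.

Let $C$ be a good cell of type $i$. A path in the skeleton of $x_i$ that starts in $C$ belongs to the skeleton of $x$ until it first reaches $Z$.
Hence a port in $C$ is connected to all other ports of its class or to $r$.
All ports outside the good cells are connected to $r$. So $x$ is linked.
For the same reason $x$ collects all vertices of $C$ that $x_i$ collects. Thus
\[ p(x)\ \ge\ p(Z)+A(\tau)\ \ge\ \tfrac12\bigl(w(Z)+w_{\rm good}\bigr)-\tfrac1Kw(V)\ \ge\ \bigl(\tfrac12-\tfrac4K\bigr)w(V). \qedhere \]
\end{proof}

\section{Bounding the loss in the recursion}\label{sec:recursion}

We now solve an instance with $\kappa$ sources up to an error $\epsilon\in(0,1]$ in both cost and prize. Let
\[ L:=\Bigl\lceil \tfrac{C_0(g+\kappa)\log n}{\epsilon}\Bigr\rceil,\qquad J:=\lceil\log n\rceil,\qquad
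   \alpha_j:=1+\tfrac jL,\qquad k_j:=\kappa+(J-j)L^{23} \]
for $j=0,\dots,J$, where $C_0$ is a sufficiently large absolute constant.
Then $\lambda\le L^2$, $\alpha_j\le2$, and $k_j\le L^{24}$.
Moreover, each of the fixed polynomials in $n$ and $L$ that occur below has logarithm at most $L$.

We construct algorithms $\Ascr_0,\dots,\Ascr_J$.
The input of $\Ascr_j$ is an instance of Euler genus at most $g$ with $k\le k_j$ sources and at most $2^j$ vertices of positive prize.
Its output is an $\alpha_j$-solution $x$ with
\begin{equation}\label{eq:invariant}
 c(x)\ \le\ \alpha_j\opt \qquad\text{and}\qquad p(x)\ \ge\ \bigl(1-\tfrac jL\bigr)q .
\end{equation}
Each call begins by discarding loops and all but the cheapest of any parallel arcs.
It ends by replacing $x$ by a basic minimum-cost flow with $\partial x=\alpha_jb$ and lower bound $1$ on the arcs of the skeleton.
This preserves \eqref{eq:invariant}, and the entries of the output are multiples of $1/L$ of size $O(n^2+k)$.

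We first treat graphs of small diameter.

\begin{lemma}\label{lem:small}
Suppose $\Ascr_{j-1}$ is given, and let $\alpha:=\alpha_{j-1}$.
Consider an instance with $k\le k_{j-1}$ sources, at most $2^j$ vertices of positive prize, integer costs, and diameter at most
$\Delta\le(nL)^{O(1)}$. With $(nL)^{O(1)}$ time and calls to $\Ascr_{j-1}$ we can compute an $\alpha$-solution of prize at least
$(1-\frac jL)q$ and cost at most
\[ (1+L^{-2})(\alpha\,\opt+2)+O\bigl(k\Delta/L^5+L^{19}\Delta\bigr). \]
\end{lemma}

\begin{proof}
We may assume $|V|\ge2$. Triangulate the faces by new arcs, and give every arc $(v,w)$ the cost $d(v,w)$.
This does not increase $\opt$, and flows can be moved back to shortest paths of the original graph without loss.
So we may assume that $G$ is $\Delta$-small. We guess the integer $\opt$.

Let $r$ be a port. By Proposition~\ref{prop:separator} there is a closed walk $Q_0$ through $r$ of cost $O(L\Delta)$ such that each component of
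$G-V(Q_0)$ contains at most $2^{j-1}$ vertices of positive prize.
Order the components arbitrarily, and group them into those before a median one, the median one, and those after it.
This gives sets $Y_1,Y_2,Y_3$, each with at most $2^{j-1}$ vertices of positive prize.
Let $E_i$ be the set of arcs with an end in $Y_i$. These three sets are disjoint. Define
\[ \mathcal{P}:=\{a\in\mathbb{R}^V: a_r=0,\ c^a\ge0\},\qquad \val(x,a):=c(x)+\langle a,\im(x)\rangle,\qquad
   \Lambda:=\alpha\,\opt+c(Q_0). \]
Note that $0\in\mathcal{P}\subseteq[-\Delta,\Delta]^V$.

We claim that for any given $a\in\mathcal{P}$ we can compute a relaxed vector $x$ with
\begin{equation}\label{eq:oracle}
 \val(x,a)\ \le\ \Lambda \qquad\text{and}\qquad p(x)\ \ge\ \bigl(1-\tfrac{j-1}{L}\bigr)q .
\end{equation}
Let $f$ be an optimum solution, and guess the prize $q_i$ that it collects in $Y_i$.
Contract $Q_0$ to a single vertex, which is a port, and unite the classes of $\Pi$ that meet $Q_0$.
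For $i=1,2,3$ call $\Ascr_{j-1}$ on the contracted graph with quota $q_i$, with costs $c^a$ on $E_i$ and zero elsewhere, and with prizes only on $Y_i$.
Let $x^i$ be the restriction of the output to $E_i$, and let $x:=Q_0+x^1+x^2+x^3$.

Clearly $\im(x)$ vanishes outside $V(Q_0)$.
A path that starts in $Y_i$ uses only arcs of $E_i$ until it reaches $Q_0$.
Hence $x$ is linked, and it collects $V(Q_0)$ and all vertices of $Y_i$ that the $i$-th output collects. This gives the bound on $p(x)$.
Since $f$ yields a solution for each of the three calls and $c^a\ge0$, we have $c^a(x)\le c(Q_0)+\alpha c^a(f)$.
By \eqref{eq:potential} this reads
\[ c(x)+\langle a,\partial x\rangle\ \le\ c(Q_0)+\alpha\,\opt+\alpha\langle a,b\rangle , \]
which proves \eqref{eq:oracle}.

Consider the polytope of all $a\in\mathcal{P}$ with $\val(x,a)\ge\Lambda+1$ for every vector $x$ that this procedure can return.
It is empty, and the procedure separates over it.
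The ellipsoid method therefore yields $(nL)^{O(1)}$ such vectors whose inequalities have no common solution in $\mathcal{P}$.
By the minimax theorem, some convex combination of them has value at most $\Lambda+1$ for all $a\in\mathcal{P}$, and we find it by linear programming.
All values $|\val(x,a)|$ are at most $(nL)^{O(1)}$. So we can round the coefficients to multiples of $2^{-\ell}$, where $2^\ell\le(nL)^{O(1)}$, and lose at most $1$.
We obtain a list of $2^\ell$ relaxed vectors, each with the prize in \eqref{eq:oracle}, whose average $\bar x$ satisfies
$\max_{a\in\mathcal{P}}\val(\bar x,a)\le\Lambda+2$.
By LP duality, a cheapest flow $z\ge0$ with $\partial z=-\im(\bar x)$ costs $\max_{a\in\mathcal{P}}\langle a,\im(\bar x)\rangle$. Hence
\[ c(\bar x)+c(z)\ \le\ \Lambda+2 . \]

Now merge the list in pairs, in $\ell\le L$ rounds, using Lemma~\ref{lem:merge} with $K=L^6$.
Let $\mu:=(1+2/K)^\ell\le1+L^{-2}$. The final vector $x$ satisfies
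\[ \im(x)=\mu\,\im(\bar x)\qquad\text{and}\qquad c(x)\le\mu\,c(\bar x)+O\bigl(Lk\Delta/K+LK^3\Delta\bigr), \]
and the prize bound has decreased by the factor $(1-8/K)^\ell\ge1-\frac1L$.
So $x+\mu z$ is an $\alpha$-solution as required.
\end{proof}

\begin{lemma}\label{lem:recursion}
For $j=0,\dots,J$ there is an algorithm $\Ascr_j$ with running time $2^{O((j+1)L^{25})}$.
\end{lemma}

\begin{proof}
For $j=0$ use Proposition~\ref{prop:short}. Let $j\ge1$ and $\alpha:=\alpha_{j-1}$.
If the zero vector is a solution that meets the quota, return it.

Compute a cheapest flow $z_0\ge0$ with $\partial z_0=b$ and an optimum dual potential $a$; so $c^a\ge0$ and $c^a(z_0)=0$.
By \eqref{eq:potential}, replacing $c$ by $c^a$ adds $\alpha_j\langle a,b\rangle$ to both sides of the cost bound in \eqref{eq:invariant}.
We may therefore assume $c(z_0)=0$.
It now suffices to find an $\alpha$-solution that satisfies \eqref{eq:invariant}, because adding $z_0/L$ turns it into an $\alpha_j$-solution at no cost.

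Let $f$ be an optimum solution as in Proposition~\ref{prop:short}.
Guess the largest cost $c_{\max}$ of an arc of $f$ and delete all more expensive arcs.
Let $\Gamma:=L^2n(3k+n)$ and $c'(e):=\lfloor\Gamma c(e)/c_{\max}\rfloor+1$, where we read $0/0$ as $1$.
Guess the integer $W:=c'(f)$. We have
\begin{equation}\label{eq:rounding}
 L^2\le W\le(nL)^{O(1)},\qquad c\le\tfrac{c_{\max}}{\Gamma}\,c',\qquad \tfrac{c_{\max}}{\Gamma}\,W\le(1+L^{-2})\,\opt .
\end{equation}

Apply Proposition~\ref{prop:ldd} to $c'$ and $\Delta:=W/L^{21}$.
Guess an ordered partition from the list for which $f$ uses at most $\lambda W/\Delta\le L^{23}$ backward arcs, counted with multiplicity.
Choose a part $V_2$ such that the union $V_1$ of the earlier parts and the union $V_3$ of the later parts each contain at most $2^{j-1}$ vertices of positive prize.
Removing the backward arcs cuts the walks of $f$ into at most $k+L^{23}\le k_{j-1}$ pieces, and each piece has at most one run in each $V_i$.
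So each induced instance $\Iscr[V_i]$ has at most $k_{j-1}$ sources.

Guess these three instances and the arcs of $f$ between them. There are $(nL)^{O(L^{24})}\le2^{O(L^{25})}$ possibilities.
Using the costs $c'$, apply $\Ascr_{j-1}$ to $\Iscr[V_1]$ and $\Iscr[V_3]$, and apply Lemma~\ref{lem:small} to $\Iscr[V_2]$.
Proposition~\ref{prop:glue} combines the results to an $\alpha$-solution $x$ with $p(x)\ge(1-\frac jL)q$ and
\[ c'(x)\ \le\ (1+L^{-2})(\alpha W+2)+O\bigl(L^{19}\Delta\bigr)\ =\ \bigl(\alpha+O(L^{-2})\bigr)W . \]
By \eqref{eq:rounding}, $c(x)\le(\alpha+O(L^{-2}))\,\opt\le\alpha_j\opt$.

We made $2^{O(L^{25})}$ calls to $\Ascr_{j-1}$. Because of the rounding, each has input size $(nL)^{O(1)}$. The time bound follows.
\end{proof}

It remains to remove the additional flow. The following argument plays the role of the bound on $a_s-a_t$ in \citet{KTV}:
a little extra flow cannot save much.

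\begin{theorem}\label{thm:bicriteria}
Given an instance of Euler genus $g$ with $\kappa$ sources and integer prizes of total at most $n^3$, and $\epsilon\in(0,1]$,
we can compute a solution of cost at most $(1+\epsilon)\opt$ and prize at least $(1-\epsilon)q$ in time $2^{((g+\kappa)\log n/\epsilon)^{O(1)}}$.
\end{theorem}

\begin{proof}
Let $x$ be the output of $\Ascr_J$. Add a vertex with an arc to each source and an arc from each sink, and put flow $\alpha_J$ on these $2\kappa$ arcs.
The resulting circulation is a convex combination of integral circulations that round every entry up or down.
Each new arc has value $2$ in a fraction $J/L$ of this combination and value $1$ otherwise.
So all new arcs have value $1$ in a fraction of at least $1-2\kappa J/L$.
Hence some integral flow $f\ge0$ with $\partial f=b$ contains the skeleton of $x$ and has
\[ c(f)\ \le\ \frac{c(x)}{1-2\kappa J/L}\ \le\ (1+\epsilon)\,\opt . \]
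A minimum-cost flow computation finds such an $f$. It is linked, and $p(f)\ge p(x)\ge(1-\epsilon)q$.
\end{proof}

\section{Meeting the budget}\label{sec:budget}

The two lemmas of this section hold in arbitrary digraphs.
Let $P$ be a walk of cost at most $B$ that is the concatenation of $P_1,\dots,P_m$, where $P_j$ leads from $v_{j-1}$ to $v_j$.
The \emph{excess} of $P_j$ is $\xi_j:=c(P_j)-d(v_{j-1},v_j)$, and we write $\xi:=\sum_j\xi_j$.
We use the potentials $\pi_j(v):=\min\{d(v_{j-1},v),B\}$ as coordinates. For every arc $(v,w)$ and every $j$,
\begin{equation}\label{eq:lipschitz}
 \pi_j(w)-\pi_j(v)\ \le\ c(v,w).
\end{equation}
A \emph{box} is a nonempty set of the form $\{v\in V: l_j<\pi_j(v)\le u_j\text{ for all }j\}$, where infinite bounds are allowed.
There are at most $(n+1)^{2m}$ boxes, and they depend only on $v_0,\dots,v_m$.
The next lemma resembles the dissections of \citet{Arora}, but the coordinates may decrease arbitrarily along an arc.

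\begin{lemma}\label{lem:boxes}
There is a binary tree of boxes with root $V$, in which every inner box is partitioned by its two children,
such that $P$ has $O(m^2\log n)$ runs in every box of the tree and
\[ \sum_{S\text{ leaf}}c(P[S])\ \le\ 3m\xi . \]
\end{lemma}

\begin{proof}
A \emph{step} is one traversal of an arc by $P$.
The \emph{gain} of a step of $P_j$ is the amount by which it raises the largest value of $\pi_j$ seen so far on $P_j$.
Its \emph{waste} is its cost minus its gain, which is nonnegative by \eqref{eq:lipschitz}.
The gains on $P_j$ sum to at least $\pi_j(v_j)=d(v_{j-1},v_j)$, so the total waste is at most $\xi$.

For a box $S$ let $\omega(S)$ be the waste of the steps inside $S$, and let $R(S):=\max_j(\max_S\pi_j-\min_S\pi_j)$ be its \emph{width}.
The gains of the steps of $P_j$ inside $S$ are the lengths of non-overlapping subintervals of $[\min_S\pi_j,\max_S\pi_j]$. Therefore
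\begin{equation}\label{eq:inside}
 c(P[S])\ \le\ mR(S)+\omega(S).
\end{equation}
We make $S$ a leaf if $R(S)\le\max\{\omega(S),\xi/n\}$.
The leaves are disjoint, so summing \eqref{eq:inside} over them gives at most $(2m+1)\xi$.

Now let $S$ be a box of the tree that is not a leaf, and let $R:=R(S)>0$.
If $R>\xi$, we call $S$ \emph{wide}, and its \emph{relevant} steps are, for each $j$, those between the first and the last visit of $P_j$ to $S$.
The slacks in \eqref{eq:lipschitz} sum to $\xi_j$ along $P_j$, so the relevant steps of $P_j$ cost at most $R+\xi_j$.
If $R\le\xi$, we call $S$ \emph{narrow}, and the relevant steps are those inside $S$.
In both cases the relevant steps cost at most $2mR$ in total; for narrow boxes this follows from \eqref{eq:inside} and $\omega(S)<R$.

Choose a coordinate $\pi_i$ that attains the width, and a threshold $\theta$ in the middle third of its range on $S$.
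A step $(v,w)$ \emph{rises} over $\theta$ if $\pi_i(v)\le\theta<\pi_i(w)$.
For uniformly random $\theta$ this has probability at most $3c(v,w)/R$.
So we can fix $\theta$ such that at most $6m$ relevant steps rise over it.
The children of $S$ are $\{v\in S:\pi_i(v)\le\theta\}$ and $\{v\in S:\pi_i(v)>\theta\}$.

It remains to count runs. Widths do not increase from parent to child, so all ancestors of a wide box are wide.
First suppose that all proper ancestors of $S$ are wide.
Then $S$ is defined by at most $2m$ thresholds, each chosen at one of these ancestors.
Between two consecutive runs of $P_j$ in $S$, the walk crosses one of these thresholds in both directions.
The rising step is relevant for the corresponding ancestor, because that ancestor contains $S$.
So $P$ has at most $m+12m^2$ runs in $S$.

A child of a narrow box has at most $6m$ more runs than its parent, since a run with $l$ rising steps yields at most $l+1$ runs in each child.
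Within $m$ generations the width drops to at most $2/3$ of its value.
Narrow boxes have widths in $(\xi/n,\xi]$, so every box has $O(m\log n)$ narrow ancestors. The bound follows.
\end{proof}

\begin{lemma}\label{lem:reduction}
Let $\epsilon\in(0,1]$, $m:=\lceil3/\epsilon\rceil$, and $\eta:=1/(3m^2)$.
Suppose a subroutine returns a solution of cost at most $(1+\eta)\opt$ and prize at least $(1-\eta)q$
for instances on induced subgraphs of $(G,c)$ with $O(m^2\log n)$ sources and integer prizes of total at most $n^3$.
Then we can compute a $(1-\epsilon)$-approximation for orienteering in $G$ with $2^{(\log n/\epsilon)^{O(1)}}$ time and subroutine calls.
\end{lemma}

\begin{proof}
If $m>n$, we enumerate all sequences of distinct vertices. So let $m\le n$.
Guess the largest prize $p_{\max}$ on an optimum walk; we may assume that it is positive.
Replace larger prizes by $0$ and every other prize by $\lfloor mn\,p(v)/p_{\max}\rfloor$.
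This loses at most a fraction $1/m$ of the optimum, and now $p(V)\le n^3$.

Take an optimum walk for the new prizes, and let $p^*$ be its prize.
For $0<j<m$ let $v_j$ be the first position at which it has collected at least $jp^*/m$, and let $v_0$ and $v_m$ be its two ends.
The vertices first visited strictly between $v_{j-1}$ and $v_j$ have prize at most $p^*/m$.
Among the $m$ subwalks, replace one of maximum excess by a shortest path.
The resulting walk $P$ has prize at least $(1-\frac1m)p^*$, and its total excess $\xi$ satisfies
\[ c(P)\ \le\ B-\xi/m . \]

We guess $v_0,\dots,v_m$. Let $\kappa=O(m^2\log n)$ be the bound in Lemma~\ref{lem:boxes}.
Our table has an entry for every box $S$, every choice of at most $\kappa$ sources and equally many sinks in $S$,
every partition of these ports, and every quota in $\{0,\dots,n^3\}$.
We process the boxes in order of increasing size.
An entry stores the cheapest of the following candidates that is a solution and meets the quota:
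\begin{itemize}
\item the outputs of the subroutine on $G[S]$ with these sources, sinks, and partition, for all quotas;
\item for every partition of $S$ into two boxes, all sums of at most one stored solution for each of the two boxes and at most $2\kappa$ arcs between them.
\end{itemize}
This takes $(n\kappa)^{O(\kappa)}$ time and calls.

View $P$ as a solution of the instance with source $s$, sink $t$, and $\Pi=\{\{s,t\}\}$, and consider the tree of Lemma~\ref{lem:boxes}.
By Proposition~\ref{prop:glue} and induction from the leaves, for each box $S$ of the tree that $P$ visits, the table contains a solution
of the induced instance with prize at least $(1-\eta)\,p(V(P)\cap S)$ and cost at most
\[ c(P[S])+\eta\sum_{S'\subseteq S,\ S'\text{ leaf}}c(P[S']). \]
For $S=V$ this cost is at most $c(P)+3m\eta\,\xi\le B$.
So we find an $s$-$t$-walk within the budget. Its original prize is at least $(1-\frac1m)^2(1-\eta)\ge1-\epsilon$ times the optimum.
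\end{proof}

Our main result is now immediate.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that, given an instance of orienteering in a digraph embedded in a surface of Euler genus $g$
and $\epsilon\in(0,1]$, computes an $s$-$t$-walk of cost at most $B$ whose prize is at least $1-\epsilon$ times the optimum, provided $d(s,t)\le B$.
Its running time is $2^{((g+1)\log n/\epsilon)^{O(1)}}$.
\end{theorem}

\begin{proof}
Use Theorem~\ref{thm:bicriteria}, with $\eta$ in place of $\epsilon$, as the subroutine in Lemma~\ref{lem:reduction}.
\end{proof}

In particular, orienteering in planar digraphs is not APX-hard unless all problems in NP can be solved in quasi-polynomial time.

\section{Undirected minor-free graphs}\label{sec:minor}

Lemma~\ref{lem:merge} needs an embedding, and we do not extend Theorem~\ref{thm:main} to all minor-free digraphs.
For undirected graphs, however, the subroutine can be obtained from the following theorem of \citet{CLPP}.
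Fix $h$. Let $G$ be a connected $K_h$-minor-free graph with positive edge costs, let $\Phi$ be the ratio of its largest to its smallest
positive distance, and let $\eta>0$.
Then one can compute in randomized polynomial time a weighted graph $H$ of treewidth $(\log(n\Phi)/\eta)^{O(1)}$ and a map $V(G)\to V(H)$
that never decreases a distance and increases each distance by a factor of at most $1+\eta$ in expectation.

\begin{theorem}
For every fixed $h$ there is a randomized algorithm for orienteering in undirected $K_h$-minor-free graphs that runs in time
$2^{(\log n/\epsilon)^{O(1)}}$, never exceeds the budget, and returns a $(1-\epsilon)$-approximation with probability at least $\frac12$.
\end{theorem}

\begin{proof}
We may assume $h\ge3$. We implement the subroutine of Lemma~\ref{lem:reduction}.
Round the costs as in \eqref{eq:rounding}, without applying a potential and with $\lceil10/\eta\rceil$ in place of $L^2$.
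If the graph is disconnected, join its components by bridges that cost more than $2W$; this creates no $K_h$-minor.
Now $\Phi$ is polynomial in $n$, $k$, and $1/\eta$.

Take the $k$ walks of an optimum solution for the rounded costs, and cut them only at the common vertices marked in the proof of Proposition~\ref{prop:short}.
Guess the ends of the at most $3k$ pieces. Any walks with these ends form a solution.
So it suffices to find cheap walks with prescribed ends that together visit prize at least $q$.

Compute $H$ with accuracy $\eta/10$, move the ends and the prizes to their images, and solve this problem exactly in $H$.
An undirected walk is described by a connected multigraph with prescribed degree parities, and it need not use an edge more than twice.
So the usual dynamic program over a tree decomposition applies.
For each walk it records which vertices of the bag are visited, their degree parities, and their partition into components, and it records the total prize collected so far.
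For width $\beta$ this takes $(\beta+2)^{O(k\beta)}$ time, up to polynomial factors.

Shortcutting the vertices of $H$ that are not images yields walks in the given graph that are no more expensive.
By Markov's inequality, their rounded cost is at most $1+\eta/5$ times the optimum with probability at least $\frac12$.
In this case they use no added bridge, and their original cost is at most $(1+\eta)\opt$.
Repeating each call $(\log n/\epsilon)^{O(1)}$ times makes all calls succeed simultaneously with probability at least $\frac12$.
If no walk within the budget is found, we return a shortest $s$-$t$-path.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem[Arora(1998)]{Arora}
S.~Arora. Polynomial time approximation schemes for Euclidean traveling salesman and other geometric problems.
\emph{Journal of the ACM} 45, 1998.

\bibitem[Arora et~al.(1998)]{AGKKW}
S.~Arora, M.~Grigni, D.~Karger, P.~Klein, and A.~Woloszyn. A polynomial-time approximation scheme for weighted planar graph TSP.
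\emph{SODA}, 1998.

\bibitem[Baker(1994)]{Baker}
B.~Baker. Approximation algorithms for NP-complete problems on planar graphs. \emph{Journal of the ACM} 41, 1994.

\bibitem[Bernstein et~al.(2022)]{BNW}
A.~Bernstein, D.~Nanongkai, and C.~Wulff-Nilsen. Negative-weight single-source shortest paths in near-linear time. \emph{FOCS}, 2022.

\bibitem[Blum et~al.(2007)]{Blum}
A.~Blum, S.~Chawla, D.~Karger, T.~Lane, A.~Meyerson, and M.~Minkoff. Approximation algorithms for orienteering and discounted-reward TSP.
\emph{SIAM Journal on Computing} 37, 2007.

\bibitem[Chekuri et~al.(2012)]{CKP}
C.~Chekuri, N.~Korula, and M.~P\'al. Improved algorithms for orienteering and related problems.
\emph{ACM Transactions on Algorithms} 8, 2012.

\bibitem[Chekuri and P\'al(2005)]{CP}
C.~Chekuri and M.~P\'al. A recursive greedy algorithm for walks in directed graphs. \emph{FOCS}, 2005.

\bibitem[Chen and Har-Peled(2008)]{CH}
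K.~Chen and S.~Har-Peled. The Euclidean orienteering problem revisited. \emph{SIAM Journal on Computing} 38, 2008.

\bibitem[Cohen-Addad et~al.(2023)]{CLPP}
V.~Cohen-Addad, H.~Le, M.~Pilipczuk, and M.~Pilipczuk. Planar and minor-free metrics embed into metrics of polylogarithmic treewidth
with expected multiplicative distortion arbitrarily close to 1. \emph{FOCS}, 2023.

\bibitem[Eppstein(2003)]{Eppstein}
D.~Eppstein. Dynamic generators of topologically embedded graphs. \emph{SODA}, 2003.

\bibitem[Erickson and Sidiropoulos(2014)]{ES}
J.~Erickson and A.~Sidiropoulos. A near-optimal approximation algorithm for asymmetric TSP on embedded graphs.
\emph{SoCG}, 2014. arXiv:1304.1810.

\bibitem[Even et~al.(1998)]{ENSS}
G.~Even, J.~Naor, B.~Schieber, and M.~Sudan. Approximating minimum feedback sets and multicuts in directed graphs.
\emph{Algorithmica} 20, 1998.

\bibitem[Feige and Singh(2007)]{FS}
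U.~Feige and M.~Singh. Improved approximation ratios for traveling salesperson tours and paths in directed graphs. \emph{APPROX}, 2007.

\bibitem[Friggstad and Mousavi(2023)]{FM}
Z.~Friggstad and R.~Mousavi. An $O(\log k)$-approximation for directed Steiner tree in planar graphs.
\emph{ICALP}, 2023. arXiv:2302.04747.

\bibitem[Gr\"otschel et~al.(1988)]{GLS}
M.~Gr\"otschel, L.~Lov\'asz, and A.~Schrijver. \emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.

\bibitem[Khuller et~al.(1993)]{KNK}
S.~Khuller, J.~Naor, and P.~Klein. The lattice structure of flow in planar graphs. \emph{SIAM Journal on Discrete Mathematics} 6, 1993.

\bibitem[K\"ohne et~al.(2018)]{KTV}
A.~K\"ohne, V.~Traub, and J.~Vygen. The asymmetric traveling salesman path LP has constant integrality ratio. arXiv:1808.06542, 2018.

\bibitem[Lipton and Tarjan(1979)]{LT}
R.~Lipton and R.~Tarjan. A separator theorem for planar graphs. \emph{SIAM Journal on Applied Mathematics} 36, 1979.

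\bibitem[Marx et~al.(2016)]{MSS}
D.~Marx, A.~Salmasi, and A.~Sidiropoulos. Constant-factor approximations for asymmetric TSP on nearly-embeddable graphs.
\emph{APPROX}, 2016. arXiv:1601.01372.

\bibitem[Mohar(1999)]{Mohar}
B.~Mohar. A linear time algorithm for embedding graphs in an arbitrary surface. \emph{SIAM Journal on Discrete Mathematics} 12, 1999.

\bibitem[Nagarajan and Ravi(2011)]{NR}
V.~Nagarajan and R.~Ravi. The directed orienteering problem. \emph{Algorithmica} 60, 2011.

\bibitem[Oveis Gharan and Saberi(2011)]{OS}
S.~Oveis Gharan and A.~Saberi. The asymmetric traveling salesman problem on graphs with bounded genus.
\emph{SODA}, 2011. arXiv:0909.2849.

\bibitem[Ren and Salavatipour(2024)]{RS}
K.~Ren and M.~Salavatipour. Approximation schemes for orienteering and deadline TSP in doubling metrics. arXiv preprint, 2024.

\bibitem[Seymour(1995)]{Seymour}
P.~Seymour. Packing directed circuits fractionally. \emph{Combinatorica} 15, 1995.

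\bibitem[Svensson et~al.(2020)]{STV}
O.~Svensson, J.~Tarnawski, and L.~V\'egh. A constant-factor approximation algorithm for the asymmetric traveling salesman problem.
\emph{Journal of the ACM} 67, 2020.

\bibitem[Thorup(2004)]{Thorup}
M.~Thorup. Compact oracles for reachability and approximate distances in planar digraphs. \emph{Journal of the ACM} 51, 2004.

\end{thebibliography}

\end{document}
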